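# Tug-of-war with noise on sparse random geometric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hölder regularity and the continuum limit for the game-theoretic graph $p$-Laplacian, $2\le p<\infty$, on $n$ uniformly sampled points with bandwidth $\varepsilon=n^{-1/d+o(1)}$. Polylogarithmic average degree suffices in dimension $d\ge3$, and degree $\exp(C\sqrt{\log n\log\log n})$ suffices in dimension two. At these scales the graph operator is not pointwise consistent. The proof is a renormalization argument in which the drift of the optimally played game is written as a divergence on the space of point configurations.

## 1. Introduction

Fix $d\ge2$ and $2\le p<\infty$. Let $w(z)=\omega(|z|)\ge0$ be a $C^2$ function supported in the closed unit ball, with $w(0)>0$ and $\int w=1$. Following Calder [C], assume that for some $s_0\in(0,1)$ and $c>0$,
$$s\,\omega(s)\le s_0\omega_0-c(s-s_0)^2\quad(0\le s\le1),\qquad \omega_0:=\omega(s_0).\tag{1.1}$$
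Put $c_w=\frac12\int wz_1^2\,dz$ and $\lambda=(p-2)c_w/(s_0^2\omega_0)$.

Let $X_n$ consist of $n$ independent uniform points in a bounded open set $D\subset\mathbb R^d$. Let $\varepsilon=\varepsilon_n\to0$ and $w_{xy}=w((y-x)/\varepsilon)$. The game-theoretic graph $p$-Laplacian is
$$\varepsilon^2\mathcal L_\varepsilon u(x)=\frac{\sum_y w_{xy}(u(y)-u(x))}{\sum_y w_{xy}}+\lambda\Big(\max_y w_{xy}(u(y)-u(x))+\min_y w_{xy}(u(y)-u(x))\Big),\tag{1.2}$$
where $y$ ranges over all of $X_n$. It is the graph version of tug-of-war with noise [PS].

### Previous results

- Calder [C] proved Hölder regularity and convergence for (1.2) when $p>d$ and $n\varepsilon^{\max(d+4,\,3d/2)}\gg\log n$.
- Arroyo, Blanc and Parviainen [ABP] developed a Krylov–Safonov theory on data clouds, valid when $n\varepsilon^{3d+4}\gg\log n$. Under a slightly stronger condition they deduced convergence of the unweighted game for every $p>2$.
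- Results near the connectivity threshold $n\varepsilon^d\asymp\log n$ are known when there is extra structure. There is an energy for $p=2$ [AV] and for the variational $p$-Laplacian [ST], and there is the graph distance for $p=\infty$ [BCR].

The arguments of [C, ABP] compare the graph operator with a continuum operator at every vertex. Even on a linear function, the averaging part of $\mathcal L_\varepsilon$ fluctuates by $(n\varepsilon^{d+2})^{-1/2}$. Such arguments therefore need degree at least $n^{2/(d+2)}$. To my knowledge, nothing was known below that scale for any $2<p<\infty$.

### The result

**Theorem.** There is $C_0=C_0(d,p,w)$ with the following property. Suppose that
$$n\varepsilon^d\ge\begin{cases}(\log n)^{C_0},&d\ge3,\\ \exp\big(C_0\sqrt{\log n\,\log\log n}\big),&d=2.\end{cases}\tag{1.3}$$

**(A) Regularity.** Let $0<\gamma<1$. For large $n$, the following holds with probability at least $1-\exp(-\log^2n)$. For every ball $B_{3r}(z)\subset D$ with $r\ge\varepsilon$, every $u:X_n\to\mathbb R$, and all $x,y\in X_n\cap B_r(z)$,
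$$|u(x)-u(y)|\le C(d,p,w,\gamma)\Big(\frac{|x-y|+\varepsilon}{r}\Big)^{\gamma}\Big(\operatorname*{osc}_{B_{2r}(z)}u+r^2\max_{B_{2r}(z)}|\mathcal L_\varepsilon u|\Big).$$

**(B) Continuum limit.** Let $\Omega\Subset D$ be a domain satisfying the exterior ball condition, and let $u_0\in C(\overline D)$. Let $\Gamma\subset\Omega$ be finite, and empty if $p\le d$. Call a vertex *labelled* if it lies outside $\Omega$ or is the vertex nearest to a point of $\Gamma$. Let $u_n=u_0$ at labelled vertices and $\mathcal L_\varepsilon u_n=0$ at the others. Then, almost surely,
$$\max_{X_n\cap\overline\Omega}|u_n-u|\to0,$$
where $u\in C(\overline\Omega)$ is $p$-harmonic in $\Omega\setminus\Gamma$ and equals $u_0$ on $\partial\Omega\cup\Gamma$.

If $n\varepsilon^d\le c\log n$, there are isolated vertices with high probability [Pe], and (A) fails. So the exponent $1/d$ in the bandwidth is optimal, and for $d\ge3$ only the power of the logarithm can be improved.

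The proof uses uniform sampling and smooth weights. It does not cover the non-uniform densities of [C, ABP], or the indicator kernel and full Pucci class of [ABP].

### The method

Linearizing (1.2) at a solution gives a non-reversible random walk with a small drift, as in [BK, SZ]. Here, however, the transition rates depend discontinuously on the whole solution, so independence cannot be used directly. Two observations replace it.

1. Rotating the slope of a solution is equivalent to rotating the points. The mean drift in a ball is therefore the derivative of a Lipschitz function of the configuration, along a measure-preserving flow that turns the points in that ball. A sum of such terms is a divergence, and can be bounded using first derivatives only.
2. The operator is odd, so turning the slope by $\pi$ reverses the sign of the homogenization error. The error is therefore bounded by its angular derivative.

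The inequality for divergences follows Pisier's proof of Meyer's inequality [Pi]. The deterministic estimates use harmonic coordinates and large-scale regularity in the spirit of [AL], and approximate viscosity solutions in the spirit of [CS].

## 2. Set-up

Put $R=n$ and $\Lambda=\log R$, and rescale space by $1/\varepsilon$. We work with $N$ independent uniform points on $\mathbb R^d/R\mathbb Z^d$. Let $X\subset\mathbb R^d$ be their periodic lift, let $k=N/R^d$, and let $\mathcal L$ be (1.2) on $X$ with $\varepsilon=1$.

The set $D/\varepsilon$ has diameter $o(R^{1/2})$. Choose $N$ so that $n$ is a most likely number of points in it. Then $k\sim n\varepsilon^d/|D|\le R$. Conditioning on this number recovers $X_n/\varepsilon$ and multiplies probabilities by at most $N+1$.

The operator is monotone: if $u-U$ has its maximum over $X\cap B_1(x)$ at $x$, then $\mathcal Lu(x)\le\mathcal LU(x)$. Also $\mathcal L(au+b)=a\mathcal Lu$ for all real $a,b$.

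**Notation.** Constants $C,c$ depend only on $d,p,w$, and $R$ is large. We write $a\lesssim b$ for $a\le\Lambda^Cb$. The supremum norm is $\|\cdot\|$. For a kernel $K$ we put $K_t=t^{-d}K(\cdot/t)$. Define
$$[\psi]_U=\sup_{x,y\in U}\frac{|\psi(x)-\psi(y)|}{1+|x-y|},\qquad E_t(\psi)=\sup_z\inf_{l\text{ affine}}\frac1t\sup_{B_t(z)}|\psi-l|,$$
and $[\psi]=[\psi]_{\mathbb R^d}$. For a unit vector $e$ let $\Delta_e=c_w(\Delta+(p-2)\partial_{ee})=a_e:\nabla^2$. For $q\neq0$ let $\Delta_q=\Delta_{q/|q|}$.

**Parameters.** Let $C_*$ be a constant, chosen last, which is much larger than all exponents implicit in $\lesssim$. These exponents depend neither on $C_*$ nor on the scale.

- If $d\ge3$, let $M$ be the least power of $2$ above $\Lambda^{2C_*}$. Put $\alpha=0$ and $\delta=M^{-1/2}$.
- If $d=2$, let $M$ be the least power of $2$ above $\exp\sqrt{C_*\Lambda\log\Lambda}$. Put $\alpha=(\log M)/\Lambda$ and $\delta=M^{-\alpha}$.

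In both cases $M^{-1/2}\le\delta\le\Lambda^{-C_*}$ and $\alpha=o(1)$. Set
$$A=M^{-200d},\quad A_t=At^\alpha,\quad \bar A=MA,\quad\kappa_t=\Lambda^{-22}A_t,\quad\Theta=A^{1/2},\quad\eta=A^{30}.$$
Thus $A_t\le\bar A\ll\Theta$ for $t\le R$. We choose $C_0$ so that (1.3) gives $k\ge\eta^{-d-3}$.

**Good clouds.** Call $X$ *good* if every cube of the grid $\eta\mathbb Z^d$ contains $k\eta^d(1\pm\eta)$ points. By Chernoff's bound, this fails with probability at most $\exp(-\Lambda^4)$. All deterministic estimates below concern good clouds, unless stated otherwise.

As in [CG, ABP], divide each cube into cells of equal volume, each containing one point. Extend functions on $X$ to be constant on cells. For $F$ supported in $B_t(z)$, $t\ge1$,
$$\Big|\frac1k\sum_{y\in X}F(y)\psi(y)-\int F\psi\Big|\le C\eta\,t^d(\|F\|+\|\nabla F\|)\sup_{B_{t+1}(z)}|\psi|.\tag{2.1}$$
A smooth function differs from its cellwise extension by at most $C\eta$ times its gradient. These errors are far below the others, and we do not record them.

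Define
$$\bar{\mathcal L}u(x)=w*u(x)-u(x)+\lambda\Big(\sup_{|z|\le1}+\inf_{|z|\le1}\Big)w(z)(u(x+z)-u(x)).$$
Then
$$|\mathcal Lu(x)-\bar{\mathcal L}u(x)|\le C\eta[u]_{B_3(x)}.\tag{2.2}$$
Writing $z_q=s_0q/|q|$, condition (1.1) gives
$$w(z)\,q\cdot z\le|q|\big(s_0\omega_0-c|z-z_q|^2\big)\qquad(|z|\le1).\tag{2.3}$$
Hence, for $\varphi\in C^3$ with $q=\nabla\varphi(x)\ne0$, Taylor expansion gives
$$|\mathcal L\varphi(x)-\Delta_q\varphi(x)|\le C\sup_{B_4(x)}\big(\eta|\nabla\varphi|+|\nabla^2\varphi|^2/|q|+|\nabla^3\varphi|\big).\tag{2.4}$$

## 3. Three deterministic lemmas

Compare best affine approximations at consecutive dyadic scales. This shows that for every ball $B_t(z)$, $1\le t\le R$, there is an affine $l$ with
$$[\psi-l]_{B_t(z)}\le C\Lambda\sup_{1\le s\le2t}E_s(\psi).\quad\text{Also,}\quad[\psi]\le C\Lambda\sup_{1\le s\le2t}E_s(\psi)+\frac{C\|\psi\|}t.\tag{3.1}$$

Let $\mathcal K$ be the set of smooth kernels supported in $B_1$ with $C^2$ norm at most one. Put
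$$\mathcal N_t(\psi)=t\sup_{K\in\mathcal K}\|K_t*\Delta_e\psi\|,$$
$$L_e\psi=w*\psi-\psi+\lambda\omega_0\big(\psi(\cdot+s_0e)+\psi(\cdot-s_0e)-2\psi\big).$$

**Lemma 1.** Let $\psi$ be bounded.

(a) For $t\ge1$, $\;E_t(\psi)\le Ct\,(\Lambda\|L_e\psi\|+R^{-9}\operatorname{osc}\psi)$.

(b) For $t,T\ge t_0\ge1$, with $s$ ranging over the numbers $2^jt_0\in[t_0,T]$,
$$E_t(\psi)\le CE_{t_0}(\psi)+C\sum_s\min(s/t,t/s)\,\mathcal N_s(\psi)+Ct\|\psi\|/T^2.$$

*Proof.* (a) Since $w\ge0$ is $C^2$, we have $|\nabla w|^2\le Cw$, so $w$ has finite Fisher information. The Fisher information of $w^{*j}$ is at most $1/j$ times that of $w$. Thus $\|\nabla w^{*j}\|_{L^1}\le Cj^{-1/2}$, and so $\|\nabla^2w^{*j}\|_{L^1}\le C/j$.

The kernel of $\exp(\tau L_e)$ is a Poisson mixture of the $w^{*j}$, convolved with a probability measure. It is therefore the sum of a measure of mass $\exp(-\tau)$ and a function whose Hessian has $L^1$ norm at most $C/(1+\tau)$. Now use
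$$\psi=\exp(R^9L_e)\psi-\int_0^{R^9}\exp(\tau L_e)L_e\psi\,d\tau.$$

(b) Let $Q$ be a mollifier supported in $B_{1/2}$ that depends only on $x\cdot a_e^{-1}x$. By Newton's theorem, $Q_2-Q=\Delta_eJ$ with $J\in C_c^\infty(B_1)$. So $(Q_{2s}-Q_s)*\psi$ is bounded by $Cs\mathcal N_s(\psi)$, and its Hessian by $C\mathcal N_s(\psi)/s$. Also $\|\psi-Q_{t_0}*\psi\|\le Ct_0E_{t_0}(\psi)$ and $\|\nabla^2Q_s*\psi\|\le C\|\psi\|/s^2$. Sum the telescoping series. ∎

**Lemma 2.** Let $\sigma>0$ be small, $t\ge\sigma^{-10}$ and $\rho=\sigma^6t$. Suppose that $[\psi]+t\|F\|+t^2[F]\le1$ on $B_{4t}(x_0)$. Assume the following for all $z\in X\cap B_{2t}(x_0)$ and all $H\in C^3(B_\rho(z))$ with $|\nabla^jH|\le\sigma^{-4}t^{1-j}$, $j=1,2,3$:

> If $\psi-H$ has its maximum over $X\cap B_\rho(z)$ at $z$, then $\Delta_eH(z)\ge F(z)-C\sigma/t$. If it has its minimum there, then $\Delta_eH(z)\le F(z)+C\sigma/t$.

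Then $t\,|K_t*(\Delta_e\psi-F)(x_0)|\le C\sigma$ for all $K\in\mathcal K$.

*Proof.* Mollify $\psi$ and $F$ at scale $\sigma t$ to get $\psi'$ and $F'$. The errors are at most $C\sigma t$ and $C\sigma/t$ respectively. Solve $\Delta_eH^\pm=F'\mp C_1\sigma/t$ in $B_{2t}(x_0)$ with boundary values $\psi'$. By Schauder estimates, $|\nabla^jH^\pm|\le C\sigma^{-3}t^{1-j}$ for $j=1,2,3$.

For large $C_1$, the hypothesis forces the maximum of $\psi-H^+$ over $X\cap B_{2t}(x_0)$ to lie within $\rho$ of the boundary. Thus $\psi\le H^++C\sigma t$, and likewise $\psi\ge H^--C\sigma t$. Since $|H^+-H^-|\le C\sigma t$, we get $|\psi-H^+|\le C\sigma t$. Integrate this against $\Delta_eK_t$. ∎

Given $u$, let $y_+(x)$ and $y_-(x)$ be points attaining the maximum and the minimum in $\mathcal Lu(x)$.

**Lemma 3.** Let $u=e\cdot x+v$, where $v$ is periodic, $[v]\le\Theta$ and $\|\mathcal Lu\|\le A^{10}$. Then $E_t(v)\lesssim A^{10}t$ for $t\ge1$. Moreover, for each $x\in X$ there is $q$ with $|q-e|\le C[v]$ such that
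$$|u(y)-u(x)-q\cdot(y-x)|\le A^9\quad(|y-x|\le1),\qquad|y_\pm(x)-x\mp z_q|\le A^4.$$

*Proof.* Let $\beta=2A^{10}$, so that $|\bar{\mathcal L}u|\le\beta$. Let $E=E_2(v)\le C\Theta$. Since $\nabla^2w$ annihilates affine functions, $\|\nabla^2w*v\|\le CE$.

Fix $h\in\mathbb R^d$ and put $\psi=v(\cdot+h)-v$. Take a point $x$ where $\psi-w*\psi$ is within $\beta$ of its supremum. Then $\psi(y)-\psi(x)\le\beta+CE|h|$ for $|y-x|\le1$. Therefore
$$-2\beta\le\bar{\mathcal L}u(x+h)-\bar{\mathcal L}u(x)\le(w*\psi-\psi)(x)+C(\beta+E|h|).$$
Thus every increment of $v-w*v$ over $h$ is at most $C(\beta+E|h|)$.

Now fix any $x$. Put $q=e+\nabla w*v(x)$ and $\varrho(z)=u(x+z)-u(x)-q\cdot z$. We have shown that $|\varrho(z)-\varrho(z')|\le C(\beta+E|z-z'|)$ on $\overline B_1$. By (2.3), the supremum and infimum in $\bar{\mathcal L}u(x)$ equal
$$\pm|q|s_0\omega_0+\omega_0\varrho(\pm z_q)+O(\beta+E^2).$$
Since $|z_q-s_0e|\le C\Theta$, it follows that $\|L_ev\|\le C(\beta+\Theta E)$. Lemma 1(a) gives $E\lesssim\beta+\Theta E$, so $E\lesssim\beta$. A second application bounds $E_t(v)$. Finally, (2.3) gives $|y_\pm-x\mp z_q|^2\lesssim\beta$. ∎

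## 4. Linear estimates

Let $y_\pm:X\to X$ commute with the periods and satisfy $|y_\pm(x)-x\mp s_0e|\le\Theta$. Consider the Markov generator
$$L\psi(x)=\frac{\sum_yw(y-x)(\psi(y)-\psi(x))}{\sum_yw(y-x)}+\lambda\sum_\pm w(y_\pm-x)(\psi(y_\pm)-\psi(x)).\tag{4.1}$$
For periodic $f$ let $\phi_t=(t^{-2}-L)^{-1}f$. By the maximum principle and the resolvent identity,
$$t^{-2}\|\phi_t\|\text{ is at most }\|f\|\text{ and is nonincreasing in }t.\tag{4.2}$$
We also use the product rule $|L(\zeta\psi)-\zeta L\psi-\psi L\zeta|(x)\le C[\zeta]_{B_2(x)}[\psi]_{B_2(x)}$.

Call $L$ *regular at scale $T$* if there is $\Phi:X\to\mathbb R^d$ such that $\Phi-\mathrm{id}$ is periodic and
$$[\Phi-\mathrm{id}]\le\Theta,\qquad\|L\Phi\|\le\Theta/T.$$
We may add constants to $\Phi$. Under the rates of $L$, the jumps of $\Phi$ have second moments $2a_e+O(\Theta)$. Hence
$$|L(H\circ\Phi)(x)-\Delta_eH(\Phi(x))|\le C\sup_{B_2(\Phi(x))}\big(\Theta|\nabla H|/T+\Theta|\nabla^2H|+|\nabla^3H|\big).\tag{4.3}$$

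**Lemma 4.** Let $L$ be regular at scale $T\le R^{3/4}$. In (b)–(e) all functions are periodic, and supports are understood modulo periods.

(a) For $\Theta^{-1/2}\le t\le T$ and $K\in\mathcal K$, with norms taken on $B_{4t}(x_0)$,
$$t\,|K_t*(L\psi-\Delta_e\psi)(x_0)|\le C\Theta^{1/20}\big([\psi]+t\|L\psi\|+t^2[L\psi]\big).$$

(b) For $1\le t\le T$, $\;[\psi]\lesssim\|\psi\|/t+t\|L\psi\|$.

(c) Let $\Theta^{-1}\le t\le T/\Lambda^2$ and $\ell\le R$. If $(\ell^{-2}-L)h=F$ and $F$ is supported in $B_t(z)$, then $[h]_{B_t(z)}\lesssim t\|F\|$.

(d) Given $h$ and $1\le t\le T$, there is $h_t$, supported within $Ct$ of the support of $h$, with
$$\|h-h_t\|/t+[h_t]+t\|Lh_t\|\le C[h].$$

(e) Let $r\le T$ be dyadic, and suppose $\|\phi_t\|\le bt$ for all dyadic $t\in[1,r]$. Let $h$ be supported in $B_{6r}(z)$ with $\|h\|+r[h]\le C$. Then $hf=F-L\Psi$, where $F$ and $\Psi$ are supported in $B_{Cr}(z)$ and
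$$\|\Psi\|/r+[\Psi]+r\|F\|\lesssim b.$$

Part (c) needs no information about scales above $T$, even when $\ell\gg T$.

*Proof.* (a) Normalize the bracket on the right to be one, and apply Lemma 2 with $\sigma=\Theta^{1/20}$ and $F=L\psi$. To check its hypothesis, suppose $\psi-H$ has its maximum over $X\cap B_\rho(z)$ at $z$. Take $\Phi(z)=z$ and $\tilde H=H+\sigma|x-z|^2/t$. On $B_{\rho/2}(z)$,
$$|\tilde H\circ\Phi-\tilde H|\le C\sigma^{-4}\Theta\rho\ll\sigma\rho^2/t.$$
So $\psi-\tilde H\circ\Phi$ has its maximum over $X\cap B_{\rho/2}(z)$ at some $z'\in B_{\rho/4}(z)$. By (4.3), $L\psi(z')\le\Delta_eH(z)+C\sigma/t$. This proves the hypothesis for maxima, and minima are symmetric.

The same argument with $F=0$ and the normalization $[\psi]+t\|L\psi\|/\sigma=1$ gives
$$\mathcal N_t(\psi)\le C\big(\Theta^{1/20}[\psi]+t\|L\psi\|\big).\tag{4.4}$$

(b) Let $\beta=\Theta[\psi]+\|L\psi\|$. On $X$,
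$$(1+2\lambda\omega_0)\psi(x)=w*\psi(x)+\lambda\omega_0\big(\psi(y_+)+\psi(y_-)\big)+O(\beta).$$
Hence the modulus of continuity $\mu$ of $\psi$ on $X$ satisfies
$$\mu(s)\le\frac{2\lambda\omega_0}{1+2\lambda\omega_0}\,\mu(s+2\Theta)+C(s[\psi]+\beta).$$
Iteration gives $\mu(s)\le C(s[\psi]+\beta)$, and therefore $\|L_e\psi\|\le C\beta$.

Use Lemma 1(a) up to the scale $t_0=\Theta^{-1/2}$, and Lemma 1(b) with (4.4) above it. Then (3.1) gives
$$[\psi]\lesssim\Theta^{1/20}[\psi]+t\|L\psi\|+\|\psi\|/t.$$
Absorb the first term.

(c) By linearity we may assume $F\ge0$ and $\|F\|=1$. Then $0\le h\le\ell^2$ and $|Lh|\le1$, and $h$ attains its maximum at some $x_0\in B_t(z)$. Put $\psi=h(x_0)-h\ge0$ and $S=20\Lambda t$. We claim that, for a constant $m$,
$$\min_{X\cap B_\rho(y)}\psi\le C(S/\rho)^mS^2\qquad\big(y\in X\cap B_S(x_0),\ \Theta^{-1/2}\le\rho\le t\big).\tag{4.5}$$

We may assume $x_0\notin B_\rho(y)$. Take $\Phi(y)=y$ and $H=|x-y|^{-m}-(4S)^{-m}$. For large $m$ and $C_1$, (4.3) shows that $\psi-C_1S^{m+2}H\circ\Phi$ is a strict supersolution where $\rho/2\le|x-y|\le8S$. It is negative at $x_0$ and positive just outside this annulus. It is therefore negative at some point within distance one of the inner sphere, which proves (4.5).

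Let $b_j=[\psi]_{B_{4jt}(x_0)}\le R^2$. If $b_1\le1$ we are done. Otherwise $b_{j+1}\le2b_j$ for some $j\le4\Lambda$. By (4.5),
$$\psi\le C\rho b_j+C(S/\rho)^mS^2\quad\text{on }B_{4(j+1)t}(x_0).$$
Composing a smooth cutoff with $\Phi$ gives a function $\zeta$ that equals one on $B_{(4j+1)t}(x_0)$, is supported in $B_{(4j+3)t}(x_0)$, and satisfies $t[\zeta]+t^2\|L\zeta\|\le C$. Apply (b) at a scale $s\le t$ to the periodization of $\zeta\psi$:
$$b_j\lesssim\frac{\rho b_j+(S/\rho)^mS^2}{s}+s+\frac st\,b_j.$$
Take $s/t=\rho/s=\Lambda^{-C'}$ with $C'$ large, and absorb. This gives $b_1\le b_j\lesssim t$.

(d) Every $y\in\mathbb R^d$ is within distance one of $\Phi(x(y))$ for some $x(y)\in X$. To see this, iterate the map $x\mapsto x+y-\Phi(x)$, rounding to $X$ at each step. Choose $x(y)$ compatibly with the periods and put $H(y)=h(x(y))$. Then $[H]\le C[h]$. Take $h_t=(Q_t*H)\circ\Phi$ for a mollifier $Q$, and use (4.3).

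(e) Let $\psi_1=\phi_1$, and $\psi_t=\phi_t-\phi_{t/2}$ for dyadic $t\in[2,r]$. Then $\|\psi_t\|\le Cbt$ and $\|L\psi_t\|\le Cb/t$. By (b), $[\psi_t]\lesssim b$. Moreover $f=r^{-2}\phi_r-\sum_tL\psi_t$.

Take $\Psi=\sum_th_t\psi_t$ and $F=hf+L\Psi$. There are $O(\Lambda)$ terms, and
$$|hL\psi_t-L(h_t\psi_t)|\le\|h-h_t\|\|L\psi_t\|+\|\psi_t\|\|Lh_t\|+C[h_t][\psi_t]\lesssim b/r.$$
The stated bounds follow. ∎

## 5. Divergences on configuration space

Let $V$ be a smooth divergence-free vector field on the torus. Moving all $N$ points along its flow preserves their law. Write $\partial_V$ for the derivative along this motion.

**Lemma 5.** Let $V_1,\dots,V_I$ be such fields with disjoint supports, and let $m_1,\dots,m_I$ be Lipschitz functions of the configuration. Let $\mathbf D=(\partial_{V_j}m_i)_{ij}$, and suppose that its Hilbert–Schmidt norm satisfies $|\mathbf D|\le b'$ almost surely. Then, for every $b>0$,
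$$\mathbb P\Big(\Big|\sum_i\partial_{V_i}m_i\Big|>\Lambda^{13}b\Big)\le\exp(-\Lambda^4)+(b'/b)^2\,\mathbb P(|\mathbf D|>b).$$

*Proof.* The flows commute, so they define a unitary representation of $\mathbb R^I$ on $L^2(\mathbb P)$. Let $\xi\in\mathbb R^I$ be its spectral variable. For $a\in\mathbb R^I$ let $\mathcal H_a$ be the multiplier $\operatorname{sgn}(a\cdot\xi)$. Up to a factor $i$, this is the Hilbert transform along a measure-preserving flow. By M. Riesz's theorem and Calderón's transference principle [Ca], its norm on $L^q$ is at most $Cq$ for $q\ge2$.

Let $a,a'$ be independent standard Gaussian vectors. For a random matrix $\mathbf A$ put
$$\mathcal R\mathbf A=\frac\pi2\,\mathbb E_{a,a'}\,\mathcal H_a\mathcal H_{a'}(a\cdot\mathbf Aa').$$
Since $\mathbb E_a[a\operatorname{sgn}(a\cdot\xi)]=\sqrt{2/\pi}\,\xi/|\xi|$, the multiplier of $\mathcal R$ is $\xi_i\xi_j/|\xi|^2$. Hence
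$$\mathcal R\mathbf D=\sum_i\partial_{V_i}m_i.$$
For a fixed matrix $\mathbf A$, the Gaussian $L^q$ norm of $a\cdot\mathbf Aa'$ is at most $Cq|\mathbf A|$. So $\|\mathcal R\mathbf A\|_{L^q}\le Cq^3\||\mathbf A|\|_{L^q}$.

Split $\mathbf D=\mathbf D1_{|\mathbf D|\le b}+\mathbf D1_{|\mathbf D|>b}$ and apply $\mathcal R$. Use Markov's inequality with $q=\Lambda^4$ for the first part and with $q=2$ for the second. ∎

**Likely events.** The next section is an induction with $O(\Lambda^2)$ steps. Each step produces an event that fails with probability at most $R^C(P+\exp(-\Lambda^4))$. Here $P$ bounds the failure probabilities of all earlier events, uniformly in their parameters. We call these events *likely*. Each of them fails with probability at most
$$R^{C\Lambda^2}\exp(-\Lambda^4)\le\exp(-\Lambda^3).$$

Only three operations are used:

- a union bound over at most $R^C$ events;
- Lemma 5 with $b'/b\le R^C$;
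- averaging: if $|Y_\theta|\le R^C$ always, and $|Y_\theta|\le b$ is likely for almost every $\theta$, where $b\ge R^{-C}$, then the average of $|Y_\theta|$ over $\theta$ is likely at most $2b$.

The last statement follows from Markov's inequality.

## 6. Renormalization

Call a periodic function $g$ *$\ell$-admissible* if $\|\nabla^jg\|\le A_\ell\ell^{1-j}$ for $0\le j\le4$. Given $g$ and a unit vector $e$, let $v$ be the periodic solution of
$$\ell^{-2}v=\mathcal Lu+f,\qquad u=e\cdot x+v,\qquad f=\ell^{-2}g-\Delta_eg.\tag{6.1}$$
For every configuration, good or not, $v$ exists and is unique by the contraction principle. The denominators in $\mathcal L$ are at least $w(0)$. So by comparison, $v$ is bounded by $R^C$ and is $R^C$-Lipschitz in the positions of the points, in $e$, and in $f$. This gives all the crude bounds required for the operations on likely events.

**Proposition 6.** For each dyadic $\ell\in[A^{-1},R^{1/2}]$, each $e$, and each $\ell$-admissible $g$, it is likely that $\|v-g\|\le\kappa_\ell\ell$.

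The following consequence is used inside the induction.

**Lemma 7.** Suppose Proposition 6 holds at scale $\rho$. Then the following is likely, simultaneously for all $z\in X$, all $u:X\to\mathbb R$ and all $\varphi\in C^3(B_{2\rho}(z))$. Suppose that $q=\nabla\varphi(z)\ne0$ and
$$\|\nabla^2\varphi\|+\rho\|\nabla^3\varphi\|\le c|q|A_\rho/\rho.$$
Put $b=|q|\kappa_\rho/\rho+\rho\|\nabla^3\varphi\|$. If $u-\varphi$ has its maximum over $X\cap B_{2\rho}(z)$ at $z$, then some $z'\in X\cap B_\rho(z)$ satisfies
$$(u-\varphi)(z')\ge(u-\varphi)(z)-Cb\rho^2,\qquad\mathcal Lu(z')\le\Delta_q\varphi(z)+Cb.$$

*Proof.* Apply the proposition to cutoffs of quadratic polynomials. Let their centres, their Hessians and the vector $e$ range over a net of mesh $R^{-5}$. By homogeneity, we obtain the following on a likely event. For every quadratic $P$ with $\nabla P(z)=q$ and $|\nabla^2P|\le c'|q|A_\rho/\rho$, there is $U$ with
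$$|U-P|\le2|q|\kappa_\rho\rho,\qquad|\mathcal LU-\Delta_qP|\le2|q|\kappa_\rho/\rho\qquad\text{on }X\cap B_{2\rho}(z).$$
Let $P$ be the second-order Taylor polynomial of $\varphi$ plus $C_1b|x-z|^2$. For large $C_1$, the maximum of $u-U$ over $X\cap B_{2\rho}(z)$ is attained at some $z'\in B_\rho(z)$. Monotonicity gives $\mathcal Lu(z')\le\mathcal LU(z')$. ∎

The analogous statement for minima follows by oddness.

### Proof of Proposition 6

By (2.4),
$$\|\mathcal L(e\cdot x+g)-\Delta_eg\|\le C(\eta+A_\ell^2/\ell+A_\ell/\ell^2).\tag{6.2}$$
For $\ell\le A^{-20}$ the right side is at most $\kappa_\ell/\ell$, and comparison proves the proposition. Now let $\ell>A^{-20}$, and assume the proposition at all smaller dyadic scales.

#### Step 1. A priori bounds

We show that, when Lemma 7 holds at all smaller scales,
$$E_t(v)\le CA_t\quad(t\ge1),\qquad[v]\le C\bar A,\qquad\|\mathcal Lu\|\le CA_\ell/\ell.\tag{6.3}$$

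For real $s\in[A^{-10},\ell]$, let $\chi_s$ be the periodic solution of
$$s^{-2}\chi_s=\mathcal L(e\cdot x+g+\chi_s)-\Delta_eg.$$
Thus $\chi_\ell=v-g$. Apply Lemma 7 at the extrema of $\chi_s$, with $\varphi=e\cdot x+g$ and $\rho\asymp\Lambda^{-11}s$. Then $b\le C\Lambda^{-11}A_s/s$, so
$$\|\chi_s\|\le C\Lambda^{-11}A_ss.\tag{6.4}$$

We claim that
$$E_t(\chi_s)\le\Lambda^{-2}A_t\quad\text{for all }t\ge1.\tag{6.5}$$
For $s=A^{-10}$, (6.2) gives $\|\chi_s\|\le C\bar A^2$, so the claim holds. Since $\chi_s$ is continuous in $s$, it suffices to assume (6.5) and improve it by a factor of two.

By (3.1), (6.4) and (6.5), $[\chi_s]\le A_s$. For $t\le A^{-2}$, Lemma 3 gives $E_t(\chi_s)\lesssim A^8$. For $t\ge s$, use (6.4).

Let $A^{-2}\le t\le s$. On any ball of radius $4t$, (3.1) gives an affine $l$ with $[\chi_s-l]\le A_t$ and $|\nabla l|\le C\bar A$. We apply Lemma 2 to $(\chi_s-l)/A_t$, with $F=0$ and $\sigma=\Lambda^{-3}$. To check its hypothesis, use Lemma 7 with
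$$\varphi=e\cdot x+g+l+A_tH,\qquad\rho\in[\sigma^6t/4,\ \sigma^6t/2].$$
Here $|q-e|\lesssim\bar A$, and
$$\|\nabla^2\varphi\|+\rho\|\nabla^3\varphi\|\le C\sigma^{-4}A_t/t\ll A_\rho/\rho,\qquad b\le C(\Lambda^{-22}\sigma^{-6}+\sigma^2)A_t/t\ll\sigma A_t/t.$$
The equation for $\chi_s$ and (6.4) then give $\Delta_eH(z)\ge-\sigma/t$ at a maximum. Minima are symmetric.

Thus $\mathcal N_t(\chi_s)\le C\Lambda^{-3}A_t$. Lemma 1(b) and (6.4) give $E_t(\chi_s)\le C\Lambda^{-3}A_t$. This proves (6.5), and (6.3) follows.

#### Step 2. Moving the points

Fix $(e,g)$. Let $L$ be (4.1), built from the optimal moves $y_\pm$ of $u$. Then $Lu=\mathcal Lu$. By (6.3), Lemma 3 applies to $u$.

Let $\dot v=\partial_Vv$ be the derivative of the values carried by the moving points. A maximum of finitely many Lipschitz functions of time has, at almost every time, the same derivative as each active function. Since the flow preserves the law, we may differentiate (6.1) at almost every configuration:
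$$\partial_V(\mathcal Lu)=s_V+L\dot v,\qquad(\ell^{-2}-L)\dot v=s_V+V\cdot\nabla f.\tag{6.6}$$
Here $s_V$ is the derivative of $\mathcal L(e\cdot x+v)$ with the values of $v$ and the choices $y_\pm$ frozen. It is linear and local in $V$, so it is defined for non-periodic $V$ too.

For divergence-free $V$ we claim that
$$|s_V(x)|\le C\sup_{B_2(x)}\big(A^4|\nabla V|+\bar A|\nabla^2V|\big).\tag{6.7}$$
Take $q$ from Lemma 3. Put $F_q(z)=w(z)\,q\cdot z$ and $\tilde V(z)=V(x+z)-V(x)$. With $z=y-x$, the frozen derivative of $w(y-x)(u(y)-u(x))$ is
$$\nabla F_q(z)\cdot\tilde V(z)+w(z)(e-q)\cdot\tilde V(z)+O(A^9\sup|\nabla V|).$$
The first term has integral zero, because $\operatorname{div}V=0$. It also vanishes at $\pm z_q$, which are critical points of $F_q$. In the second term, the linear part of $\tilde V$ cancels between $z$ and $-z$, and $|e-q|\le C\bar A$. The derivative of the denominator in $\mathcal L$ multiplies the averaging term of $\mathcal Lu$, which is $O(A^9)$. Now (2.1) and Lemma 3 give (6.7).

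For a traceless matrix $Z$, write $s_Z$ for the source corresponding to $V=Zx$. By (6.7),
$$\|s_Z\|\le CA^4|Z|,\qquad|s_V(x)-s_{\nabla V(x)}(x)|\le C\bar A\sup_{B_2(x)}|\nabla^2V|.\tag{6.8}$$
Since $w$ is radial,
$$s_Z=L(e\cdot Zx)\quad\text{for antisymmetric }Z.\tag{6.9}$$

#### Step 3. The linearized correctors

Put $\phi^Z_t=(t^{-2}-L)^{-1}s_Z$. We prove by induction on dyadic $T\in[1,\ell]$ that the following is likely:
$$\|\phi_T^Z\|\le\Lambda^2A_TT\quad\text{for all traceless }Z\text{ with }|Z|\le1.\tag{6.10}$$
For $T\le M/\Theta$ this follows from (4.2) and (6.8). Let $T>M/\Theta$, and assume (6.10) at smaller scales. Put
$$r=T/M,\qquad\nu=A/M^{d+2}.$$
Every quantity that is $\lesssim\Theta^{1/20}M\bar A$ is smaller than $\nu$.

**(i) Regularity of $L$.** By (4.2), $\|\phi^Z_t\|\lesssim A_Tt$ for $t\le\Lambda^6T$. Choose antisymmetric matrices $Z_i$ of bounded norm such that the vectors $Z_i^{\mathsf T}e$ form an orthonormal basis of $e^\perp$. Define $\Phi_t$ by
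$$e\cdot\Phi_t=u,\qquad Z_i^{\mathsf T}e\cdot\Phi_t=e\cdot Z_ix+\phi_t^{Z_i}.$$
By (6.3) and (6.9), $\|L\Phi_t\|\lesssim\bar A/t$.

We have $[\phi_1^Z]\le CA^4$. If $L$ is regular at scale $t/2$, then Lemma 4(b) gives $[\phi^Z_t-\phi^Z_{t/2}]\lesssim A_T$. There are $O(\Lambda)$ dyadic scales. By induction on $t$, therefore,
$$[\phi^Z_t]\lesssim A_T\text{ and }L\text{ is regular at scale }t,\quad\text{for dyadic }t\le\Lambda^6T.\tag{6.11}$$

**(ii) The response to a local flow.** Fix $Z$. Let $\zeta$ be a smooth cutoff that equals one on $B_5$ and is supported in $B_6$. The field
$$V^0_i=\frac1d\sum_j\partial_j\Big(\zeta\,\big((Zx)_ix_j-(Zx)_jx_i\big)\Big)$$
is divergence-free and equals $Zx$ on $B_5$. Let $V_z=rV^0((\cdot-z)/r)$, periodized, and let $\dot v=\partial_{V_z}v$.

Expand $\nabla V_z$ in a basis of traceless matrices. By (6.8), Lemma 4(e) and the bound $\|\nabla f\|\le C\bar A/\ell^2$,
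$$s_{V_z}+V_z\cdot\nabla f=F-L\Psi,\qquad\|\Psi\|/r+[\Psi]+r\|F\|\lesssim\bar A,$$
with $F$ and $\Psi$ supported in $B_{Cr}(z)$. Thus $(\ell^{-2}-L)(\dot v-\Psi)=F-\ell^{-2}\Psi$. Lemma 4(c) and (4.2) give
$$[\dot v]_{B_{\Lambda^3T}(z)}\lesssim M\bar A,\qquad\ell^{-2}\|\dot v\|\lesssim\bar A/r.\tag{6.12}$$

**(iii) The key identity.** Define the consistency defect, as a distribution, by
$$\xi=\mathcal Lu-\Delta_ev=(\ell^{-2}-\Delta_e)(v-g).$$
Fix a radial mollifier $K$ supported in $B_1$. A discrete version of $K_r*\xi(z)$ is
$$m_z=\frac1k\sum_yK_r(y-z)\mathcal Lu(y)-\frac1{k^2}\sum_{y,y'}\Delta_eK_r(y-z)\,K_r(y'-z)\,(v(y)-v(y')).$$
This is an $R^C$-Lipschitz function on the whole configuration space.

Let $|z'-z|\le2\Lambda^2T$. Differentiate $m_{z'}$, and replace sums by integrals using (2.1), (6.3) and (6.12). The term in which $K_r(y'-z')$ is differentiated integrates to zero, since both of its kernels have mean zero. We obtain
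$$\begin{aligned}\partial_{V_z}m_{z'}={}&K_r*(s_{V_z}+L\dot v-\Delta_e\dot v)(z')\\&+\int V_z(y)\cdot\big(\nabla K_r(y-z')\,\mathcal Lu(y)-\nabla\Delta_eK_r(y-z')\,v(y)\big)\,dy+O(\nu/r).\end{aligned}\tag{6.13}$$

If $|z'-z|\ge20r$, then $V_z$ and $s_{V_z}$ vanish on $B_{5r}(z')$, and $L\dot v=\ell^{-2}\dot v$ there. Lemma 4(a) and (6.12) give
$$|\partial_{V_z}m_{z'}|\le C\nu/r\qquad(20r\le|z-z'|\le2\Lambda^2T).\tag{6.14}$$

Now take $z'=z$, and put $W(z)=\partial_{V_z}m_z$. For $t\in\{r,T\}$ let $h=\dot v-\phi^Z_t$. On $B_{4r}(z)$ we have $s_{V_z}=s_Z$, so there
$$Lh=\ell^{-2}\dot v-V_z\cdot\nabla f-t^{-2}\phi_t^Z,\qquad[h]+r\|Lh\|+r^2[Lh]\lesssim M\bar A.$$
By Lemma 4(a), we may replace $\dot v$ by $\phi_t^Z$ in (6.13), with error $O(\nu/r)$. Put $K^Z=Zx\cdot\nabla K$, and define the commutator
$$\mathcal C_Z=\Delta_e(Zx\cdot\nabla)-(Zx\cdot\nabla)\Delta_e=2(Za_e):\nabla^2.$$
Then (6.13) becomes
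$$W=K_r*\big((t^{-2}-\Delta_e)\phi_t^Z+\mathcal C_Zv\big)+K_r^Z*\xi+O(\nu/r),\qquad t\in\{r,T\}.\tag{6.15}$$
By Fubini's theorem, this holds at almost every $z$, almost surely on the likely event under consideration. Take $t=r$, and use (6.3) and the induction hypothesis:
$$|W|\le C\Lambda^2A_r/r.\tag{6.16}$$

**(iv) Cancellation.** Let $G$ be the Green function of $T^{-2}-\Delta_{e'}$ on $\mathbb R^d$, for any fixed unit vector $e'$. We claim that it is likely that
$$\|G*W\|\lesssim\delta A_TT.\tag{6.17}$$
We use the standard bounds
$$G(x)\le C|x|^{2-d}\exp(-c|x|/T)\quad(d\ge3),\qquad G(x)\le C(T/|x|)^{1/2}\exp(-c|x|/T)\quad(d=2).$$

Since $G*W$ is $R^C$-Lipschitz, it suffices by a union bound to treat one point $x$. The region $|z-x|>\Lambda^2T$ contributes less than any power of $1/R$. By (6.16), the region $|z-x|<r$ contributes at most $C\Lambda^2M^{1/2}rA_r\lesssim\delta A_TT$.

The remaining integral is the average over $z_0\in[0,20r)^d$ of
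$$\sum_ic_iW(z_i)=\sum_i\partial_{V_{z_i}}(c_im_{z_i}),\qquad c_i=(20r)^dG(x-z_i).$$
Here $z_i$ ranges over the points of $z_0+20r\mathbb Z^d$ with $r\le|z_i-x|\le\Lambda^2T$. There are $I\lesssim M^d$ such points, and the fields $V_{z_i}$ have disjoint supports.

The bounds on $G$ show that $(\sum c_i^2)^{1/2}$ is at most $Cr^2M^{1/2}$ if $d\ge3$, and at most $Cr^2M$ if $d=2$. In both cases this bound equals $C\delta rTA_T/A_r$. By (6.14) and (6.16), the matrix $\mathbf D=(c_i\partial_{V_{z_j}}m_{z_i})$ likely satisfies
$$|\mathbf D|\le C\Big(\sum_ic_i^2\Big)^{1/2}\,\frac{\Lambda^2A_r+I^{1/2}\nu}r\lesssim\delta A_TT.$$
Lemma 5 and averaging over $z_0$ prove (6.17).

**(v) Closing the inner induction.** Take $e'=e$ and convolve (6.15), for $t=T$, with $G$:
$$K_r*\phi_T^Z=G*W-G*K_r*\mathcal C_Zv-G*K_r^Z*(\mathcal Lu-\Delta_ev)+O(M\nu T).$$
By (6.3), the term containing $\mathcal Lu$ is at most $CA_TT$.

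For $J\in\{K,K^Z\}$, (3.1) and (6.3) give
$$|\nabla J_r*v(y)-\nabla J_r*v(x)|\le C\Lambda A_T(1+|x-y|/T).$$
Also $\int\nabla G=0$ and $\int|\nabla G|(1+|x|/T)\,dx\le CT$. Moving one derivative onto $G$, we get $\|G*J_r*\nabla^2v\|\le C\Lambda A_TT$.

Finally, $\|\phi^Z_T-K_r*\phi^Z_T\|\lesssim rA_T$ by (6.11). Altogether,
$$\|\phi^Z_T\|\le(C\Lambda+\Lambda^C\delta)A_TT\le C\Lambda A_TT.$$
Applying this to a basis of traceless matrices proves (6.10).

#### Step 4. Turning the slope

Let $Z$ generate the rotations of a plane containing $e$. For $\theta\in[0,\pi]$ put
$$e_\theta=\exp(-\theta Z)e,\qquad g_\theta=g\cos\theta.$$
Let $v_\theta,f_\theta,\xi_\theta,W_\theta$ be the corresponding objects, with $T=\ell$ and $r=\ell/M$. Steps 1–3 apply for each $\theta$. Since $(e_\pi,g_\pi)=(-e,-g)$ and $\mathcal L$ is odd,
$$\xi_\pi=-\xi_0.\tag{6.18}$$

We have $\partial_\theta(e_\theta\cdot x)=e_\theta\cdot Zx$ and $\partial_\theta\Delta_{e_\theta}=-\mathcal C_Z$. Let $h=\partial_\theta v_\theta-\phi_\ell^Z$, with all operators taken at the parameter $\theta$. By (6.9), for almost every $\theta$,
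$$(\ell^{-2}-L)h=\partial_\theta f_\theta,$$
$$\partial_\theta\xi_\theta=(\ell^{-2}-\Delta_{e_\theta})\phi_\ell^Z+\mathcal C_Zv_\theta+(L-\Delta_{e_\theta})h.$$

By (4.2) and Lemma 4(b), $[h]+\ell\|Lh\|+\ell^2[Lh]\lesssim\bar A$. So Lemma 4(a) bounds $K_r*(L-\Delta_{e_\theta})h$ by $\nu/r$. Moreover $K^Z=0$, because $K$ is radial and $Z$ is antisymmetric. Thus (6.15) gives
$$\partial_\theta(K_r*\xi_\theta)=W_\theta+O(\nu/r).$$

Let $G$ be the Green function of $\ell^{-2}-\Delta_e$, for the original vector $e$. By (6.17), (6.18) and averaging over $\theta$, it is likely that
$$2\|K_r*(v-g)\|=\|G*K_r*(\xi_0-\xi_\pi)\|\le\int_0^\pi\|G*\partial_\theta(K_r*\xi_\theta)\|\,d\theta\lesssim\delta A_\ell\ell.$$
By (6.5), $v-g$ differs from its mollification by at most $CrA_r\le C\delta A_\ell\ell$. Hence
$$\|v-g\|\le\Lambda^{C-C_*}A_\ell\ell\le\kappa_\ell\ell$$
if $C_*$ is large. This proves Proposition 6. ∎

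## 7. Proof of the Theorem

Consider the likely event that $X$ is good and Lemma 7 holds at all dyadic scales in $[A^{-1},R^{1/2}]$. By Section 2, with probability at least $1-\exp(-\log^2n)$, the set $X_n/\varepsilon$ is the restriction of such a configuration. By Borel–Cantelli, this holds almost surely for all large $n$. The rest of the proof is deterministic.

**Lemma 8.** For each $\tau\in(0,1)$ there is $t_*$ such that the following holds when $n\ge t_*$ and $t_*\le t\le R^{1/2}$. Suppose that $t|\nabla\varphi(z)|\ge\tau$, and that $t^j|\nabla^j\varphi|\le1/\tau$ on $B_{\tau t}(z)$ for $j=1,2,3$. If $u-\varphi$ has its maximum over $X\cap B_{\tau t}(z)$ at $z$, then some $z'\in X\cap B_{\tau t/2}(z)$ satisfies
$$(u-\varphi)(z')\ge(u-\varphi)(z)-\tau,\qquad\mathcal Lu(z')\le\Delta_{\nabla\varphi(z)}\varphi(z)+\tau t^{-2}.$$

*Proof.* If $t\le A^{-3}$, take $z'=z$ and use (2.4). Otherwise apply Lemma 7 with $\rho/A_\rho\asymp t/\Lambda$. Then $A^{-1}\le\rho\le\bar At$, and $t^2b\le C\tau^{-1}(\Lambda^{-21}+\bar A)\to0$. ∎

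Suppose now that $t_n\to\infty$ and $t_n\le R^{1/2}$. Suppose the functions $u_n(z_n+t_n\,\cdot)$ are locally uniformly bounded, and $t_n^2(\mathcal Lu_n)(z_n+t_n\,\cdot)\to0$ locally uniformly. Lemma 8 and the usual argument [BS] show that their upper and lower half-relaxed limits are viscosity sub- and supersolutions of the $p$-Laplace equation, for test functions with nonzero gradient. By [JLM], this notion satisfies the comparison principle on bounded domains, and its solutions are exactly the $p$-harmonic functions.

We also need a strong maximum principle at the scale of one edge. Suppose that $\vartheta=\text{const}-(u_1-u_2)$ satisfies $\vartheta(y)=0$. Suppose also that $-o(1)\le\vartheta\le O(1)$ and $\bar{\mathcal L}u_i=o(1)$, uniformly on balls of fixed radius about $y$. Subtracting the two equations gives
$$w*\vartheta\le C\vartheta+o(1).$$
Iterating, $w^{*j}*\vartheta(y)=o(1)$ for each $j$. Since $w(0)>0$,
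$$\vartheta(y+\cdot)\to0\quad\text{in }L^1_{\rm loc}.\tag{7.1}$$
The same conclusion holds if the equations fail on a set of volume $o(1)$ that does not contain $y$.

### Proof of (A)

Work in rescaled variables, and normalize $\operatorname{osc}u+r^2\|\mathcal Lu\|\le1$ on $B_{2r}$. Let $d_{xy}$ be the distance from $\{x,y\}$ to $\partial B_{2r}$. It suffices to bound
$$S=\max_{x,y\in X\cap B_{2r}}d_{xy}^\gamma\,\frac{u(x)-u(y)}{(1+|x-y|)^\gamma}.$$

Suppose that $S\to\infty$ along a sequence with $n\to\infty$. Take a maximizing pair $x,y$, and let $t=1+|x-y|$. Then $t/d_{xy}\to0$. The function $\tilde u=d_{xy}^\gamma(u-u(y))/S$ has $\tilde u(y)=0$ and $\tilde u(x)=t^\gamma$. On $B_{jt}(y)$, for each fixed $j$, it satisfies
$$|\tilde u(x')-\tilde u(y')|\le(1+o(1))(1+|x'-y'|)^\gamma,\qquad\mathcal L\tilde u=o(t^{\gamma-2}).\tag{7.2}$$

If $t\to\infty$ along a subsequence, then $t^{-\gamma}\tilde u(y+t\,\cdot)$ subconverges to a nonconstant entire $p$-harmonic function of sublinear growth. This contradicts the interior gradient estimate for $p$-harmonic functions.

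If $t$ stays bounded, put $h=x-y$ and $\vartheta=t^\gamma-(\tilde u(\cdot+h)-\tilde u)$. By (2.2) and (7.2), (7.1) applies. So the averages of $\tilde u$ over $B_1(y+2h)$ and $B_1(y)$ differ by $2t^\gamma-o(1)$. By (7.2) they differ by at most $(2t)^\gamma+o(1)$. This is impossible, since $\gamma<1$. ∎

### Proof of (B)

Assume $\|u_0\|\le1$. On a good cloud every vertex in $\Omega$ is connected to a label. Hence $u_n$ exists, is unique, and satisfies $|u_n|\le1$ by the graph maximum principle [C, Section 2].

Let $u^*$ and $u_*$ be the half-relaxed limits of $u_n$ in the original variables. They are a subsolution and a supersolution in $\Omega\setminus\Gamma$. By comparison and oddness, it suffices to show that $u^*\le u_0$ on $\partial\Omega\cup\Gamma$.

*Boundary points.* Let $x_0\in\partial\Omega$, and choose a ball with $\overline B_\rho(y)\cap\overline\Omega=\{x_0\}$. For $\beta>0$ put
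$$\varphi(x)=u_0(x_0)+\beta+C_1(\rho^{-m}-|x-y|^{-m}).$$
For large $m$ and $C_1$, there is a neighbourhood $\Omega'$ of $\overline\Omega$ on which $\varphi$ is a strict supersolution with nonzero gradient, and $\varphi>u_0$ on $\Omega'\setminus\Omega$.

Suppose that $\max_{\Omega'}(u_n-\varphi)$ stays above a positive constant along a subsequence. Then the maximum is attained in $\Omega$. Lemma 8, with $t=1/\varepsilon$ and small $\tau$, gives a vertex in $\Omega$ at which $\mathcal L_\varepsilon u_n<0$ and $u_n>\varphi$. By enlarging $C_1$ we may assume that $\varphi>1$ near $\Gamma$, so this vertex is unlabelled. That is a contradiction. Thus $u^*(x_0)\le u_0(x_0)+\beta$ for every $\beta>0$.

*Isolated labels.* Let $p>d$ and $x_0\in\Gamma$. Fix $0<\gamma<(p-d)/(p-1)$, so that $|x|^\gamma$ is a strict supersolution away from the origin. In rescaled variables, let $z$ be the vertex labelled by $x_0$. Let $r=r_0/\varepsilon$, with $r_0$ so small that $B_{2r}(z)$ contains no other label.

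Consider the maximum of $u_n-3(|x-z|/r)^\gamma$. It is not attained where $|x-z|\ge r$, since $|u_n|\le1$. By homogeneity and Lemma 8 with $t=|x-z|$, it is not attained where $t_*\le|x-z|<r$, for a fixed $t_*$. Hence
$$u_n(x)\le\mu_n+3(|x-z|/r)^\gamma,\qquad\mu_n:=\max_{B_{t_*}(z)}u_n.\tag{7.3}$$

Put $\vartheta=\mu_n-u_n$. We claim that $\vartheta(z)\to0$. We may assume that $\mu_n$ is attained away from $z$. By (7.3), (7.1) applies, with the cell of $z$ as the exceptional set. So there is a vertex $x\ne z$ with $w(z-x)\ge w(0)/2$ and $\vartheta(x)=o(1)$.

In the equation $\mathcal Lu_n(x)=0$, the average and the maximum are at most $o(1)$. The minimum is at most $-\frac12w(0)\vartheta(z)+o(1)$. Since $\lambda>0$, the claim follows.

Now (7.3) gives $u^*(x_0)\le u_0(x_0)$. ∎
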